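\documentclass[conference]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\sq}{\sigma_{\mathrm{q}}}
\newcommand{\scl}{\sigma_{\mathrm{c}}}
\newcommand{\sst}{\sigma_{\mathrm{st}}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{\textit{Step #1}}:}

\begin{document}

\title{Quantum Secrets Can Be Cheaper to Share than Classical Secrets by an Unbounded Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear secret sharing scheme for a self-dual access structure can be turned into a scheme for quantum secrets with the same share sizes (Smith, 2000). Conversely, every stabilizer scheme yields a classical scheme with the same information ratio. It has not been known whether general quantum codes can share a long quantum secret more cheaply than any classical scheme can share a long classical one. We show that they can, by an unbounded factor. For a constant $c>0$ and infinitely many $n$, we construct a self-dual access structure on $n$ parties whose quantum information ratio is $1$, the smallest possible value, while every classical scheme, linear or not, has ratio at least $(\log n)^c$. Both kinds of schemes are allowed vanishing error. It follows that stabilizer codes, over arbitrary finite abelian groups, can be limited to a vanishing fraction of the rate at which general codes protect quantum data against a prescribed family of erasures.
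\end{abstract}

\section{Introduction}

Secret sharing was introduced by Shamir \cite{Shamir} and Blakley \cite{Blakley}. A dealer distributes shares to $n$ parties so that the qualified sets can recover a secret and the other sets learn nothing about it. The cost of a scheme is its information ratio, which is the size of the largest share divided by the size of the secret. In quantum secret sharing \cite{HBB,CGL}, the secret and the shares are quantum systems. Such a scheme is an erasure code for a prescribed family of erasure patterns, so the same problem describes distributed quantum storage \cite{SunJafar}.

The quantum problem has closely followed the classical one. For self-dual access structures, Smith \cite{Smith} converted linear classical schemes into quantum schemes with the same share sizes. The matroidal schemes of \cite{SarRau} and the storage codes of \cite{SunJafar} also come from linear codes. On the converse side, Csirmaz's lower bound \cite{Csirmaz97} has a quantum counterpart \cite{Sarvepalli}. The known advantages of quantum shares are of a different kind. For a \emph{classical} secret, superdense coding can save a factor of two \cite{Gottesman}, and qubit shares can realize access structures that one-bit shares cannot \cite{Matsumoto}. Superdense coding does not apply to a quantum secret, for which every important share is at least as large as the secret \cite{Gottesman}.

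\textbf{Open Problem}: Is there an access structure for which sharing a quantum secret has a smaller optimal information ratio than sharing a classical secret with classical shares? Can general quantum codes have a much smaller ratio than stabilizer codes?

We answer both questions affirmatively. The quantum ratio can have its minimum value $1$ while the classical and the stabilizer ratios are arbitrarily large.

The closest earlier work is on duality. Kaced \cite{Kaced} showed that the dual of a limit of entropy functions need not be such a limit. Csirmaz \cite{Csirmaz20} deduced that an access structure and its dual can have different information ratios when small errors are allowed. For perfect schemes, see \cite{PerfectDual} and the references there. These separations are classical and are by constant factors. We use the example of Kaced and Csirmaz as a black box. A purification of a classical distribution carries both its entropy function and the dual function, and this is the source of the quantum advantage.

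The main difficulty is to turn a small gap into an unbounded one. An information inequality that rules out shares of the minimum size usually says nothing about shares that are a few times larger, because the extra entropy absorbs the violation. We deal with this by nesting a gadget inside itself. At each level, the mutual information between two groups of parties must grow, since otherwise the level would contain a classical object that does not exist.

Several ingredients come from elsewhere. Our product of matroids is modeled on the lexicographic products of Blasiak, Kleinberg and Lubetzky \cite{BKL}. Conditionally independent copies go back to Zhang and Yeung \cite{ZY}, and adding up mutual informations along a chain goes back to \cite{Csirmaz97}. The passage from pure states to self-dual matroids by splitting subsystems follows Mat\'u\v{s} \cite{MatusQ}. The purity computation is the usual one for random tensor networks \cite{RTN}.

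\subsection{Summary of Contributions}
\begin{enumerate}[leftmargin=*]
\item We give self-dual access structures with quantum ratio $1$ and with classical and stabilizer ratios at least $(\log n)^c$ (Section \ref{sec:main}).
\item For the lower bound, we build matroids whose duals are limits of entropy functions, but whose ports need large classical shares (Section \ref{sec:classical}).
\item For the upper bound, we embed the port of any matroid with such a dual in a self-dual access structure of quantum ratio $1$ (Section \ref{sec:quantum}).
\end{enumerate}

\section{System Model and Background}

\subsection{Notation}
We write $[s]=\{1,\dots,s\}$ and omit the braces around singletons. Logarithms are binary. For a set function $f$, put
\begin{align*}
f(A|C)&=f(A\cup C)-f(C),\\
I_f(A;B|C)&=f(A|C)-f(A|B\cup C).
\end{align*}
A matroid $M$ has ground set $E(M)$, rank function $r_M$, rank $r(M)$, closure $\cl_M$ and dual $M^*$; see \cite{Oxley}. For a quantum state $\psi$, the reduced state on $A$ is $\psi_A$.

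\subsection{System Model}
An access structure on a finite set $P$ is an upward closed family $\Gamma$ of subsets of $P$, with $P\in\Gamma$ and $\emptyset\notin\Gamma$. It is \emph{self-dual} if exactly one of $A$ and $P\setminus A$ belongs to $\Gamma$, for every $A\subseteq P$.

\begin{defn}[Classical $\epsilon$-Scheme]
The secret $X_0$ is uniform on $q\ge2$ values, and party $i$ receives $X_i$ from a finite alphabet $\mathcal{X}_i$. Each $Q\in\Gamma$ can guess $X_0$ from $X_Q$ with error probability at most $\epsilon$. For each $U\notin\Gamma$, the law of $(X_0,X_U)$ is within total variation distance $\epsilon$ of the product of its two marginals. The ratio is $\max_i\log|\mathcal{X}_i|/\log q$.
\end{defn}

\begin{defn}[Quantum $\epsilon$-Scheme]
The encoder is a channel from $\mathbb{C}^q$, $q\ge2$, to $\bigotimes_{i\in P}\mathcal{H}_i$. Each $Q\in\Gamma$ has a decoder whose composition with the encoder is within $\epsilon$ of the identity. For each $U\notin\Gamma$, the induced channel to $U$ is within $\epsilon$ of a constant channel. Distances are in the diamond norm. The ratio is $\max_i\log\dim\mathcal{H}_i/\log q$.
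\end{defn}

\begin{defn}[Stabilizer Scheme]
This is a quantum scheme in which $\mathcal{H}_i=\mathbb{C}^{A_i}$ for finite abelian groups $A_i$, and the encoder is an isometry onto a joint eigenspace of commuting Weyl (generalized Pauli) operators. The code may involve one further system of this form, which is discarded.
\end{defn}

\begin{defn}[Information Ratios]
For each of the three classes, take the infimum of the ratios of all $\epsilon$-schemes for $\Gamma$ and let $\epsilon\to0$. The limits are denoted by $\scl(\Gamma)$, $\sq(\Gamma)$ and $\sst(\Gamma)$.
\end{defn}

\subsection{Entropy and Matroid Definitions}

\begin{defn}[Almost Entropic Function]
A function on the subsets of $E$ is almost entropic if it is a limit of functions $A\mapsto\lambda H(X_A)$, where $\lambda>0$ and $(X_e)_{e\in E}$ are finite random variables. A matroid is almost entropic if its rank function is. We write $\mathcal{D}$ for the class of matroids whose duals are almost entropic.
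\end{defn}

Almost entropic functions form a closed convex cone. The class is closed under restriction, direct sums, grouping of elements, and conditioning $f\mapsto f(\cdot|C)$.

\begin{prop}[Mat\'u\v{s} \cite{Matus07}; see also \cite{MatusCsirmaz,Csirmaz20}]\label{prop:ext}
Let $f$ be almost entropic on $E$, let $F\subseteq E$ and let $a\ge0$. Extend $f$ to a new element $z$ by
\[
f(A\cup z)=\min\{f(A)+a,\ f(A\cup F)\},\quad A\subseteq E.
\]
Then the extension is almost entropic.
\end{prop}

Taking $F=\{e\}$ and conditioning on $z$ gives the following consequence, called \emph{tightening}. If $0\le a\le f(e|E\setminus e)$, then $f$ stays almost entropic when $a$ is subtracted from its value on every set containing $e$.

For a matroid and $a=1$, we say that $z$ is \emph{added freely on $F$}. If $z_1,\dots,z_s$ are added freely on $F_1,\dots,F_s\subseteq E$, then induction gives, for $A\subseteq E$ and $I\subseteq[s]$,
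\begin{equation}\label{eq:free}
r(A\cup z_I)=\min_{J\subseteq I}\Big\{r\Big(A\cup\bigcup_{j\in J}F_j\Big)+|I\setminus J|\Big\}.
\end{equation}

\begin{prop}[Kaced \cite{Kaced}, Csirmaz \cite{Csirmaz20}]\label{prop:kaced}
There is a matroid $M_0\in\mathcal{D}$ that is not almost entropic.
\end{prop}

\begin{prop}[Chan and Yeung \cite{ChanYeung}]\label{prop:cy}
Let $f$ be almost entropic on $E$. There are finite sets $C$ of $E$-tuples and numbers $\Lambda\to\infty$ such that, for each $J\subseteq E$, a uniform element of $C$ has a uniform projection onto the set $C_J$ of its possible values on $J$, and $\log|C_J|=(f(J)+o(1))\Lambda$.
\end{prop}

\begin{defn}[Port and Realization]
Let $0$ be a non-loop element of a matroid $K$. The port of $K$ at $0$ is the family of sets $A\subseteq E(K)\setminus0$ with $0\in\cl_K(A)$. A \emph{$\sigma$-realization} of an access structure $\Gamma$ on $P$ is an almost entropic function $f$ on $P\cup0$ such that $f(i)\le\sigma$ for $i\in P$, $f(0|A)=0$ for $A\in\Gamma$, and $f(0|A)=1$ for $A\notin\Gamma$.
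\end{defn}

\section{Unbounded Quantum Advantage in Terms of Information Ratio}\label{sec:main}

This section defines the product from which our examples are built and proves the main theorem from the results of Sections \ref{sec:classical} and \ref{sec:quantum}.

\begin{defn}[$M\circ N$: Product of $M$ and $N$]
Let $b_1,\dots,b_s$ be a fixed basis of $N$. Take the direct sum of $s$ copies of $M$ and of one copy $N_e$ of $N$ for each $e\in E(M)$. Write $e^j$ for $e$ in the $j$-th copy of $M$, and $b_{e,j}$ for $b_j$ in $N_e$. For all $e$ and $j$, add $z_{e,j}$ freely on $\{e^j,b_{e,j}\}$. Then contract all the $z_{e,j}$. The result is $M\circ N$. The \emph{block} of $e$ is $\hat e=\{e^1,\dots,e^s\}\cup E(N_e)$, and $\hat A=\bigcup_{e\in A}\hat e$.
\end{defn}

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for infinitely many $n$, some self-dual access structure $\Gamma$ on $n$ parties satisfies
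\[
\sq(\Gamma)=1,\qquad \sst(\Gamma)\ge\scl(\Gamma)\ge(\log n)^c.
\]
\end{thm}

\begin{proof}
Fix an integer $\sigma\ge2$. We use the following two results.
\begin{itemize}[leftmargin=*]
\item Theorem \ref{thm:classical} gives a matroid $K\in\mathcal{D}$ with at most $2^{\sigma^{O(1)}}$ elements whose port at an element $0$ has no $\sigma$-realization.
\item Theorem \ref{thm:quantum} gives a self-dual $\Gamma$ on $n\le4|E(K)|$ parties with $\sq(\Gamma)=1$. The parties include the elements of $E(K)\setminus0$ and a further set $Z$. For $A\subseteq E(K)\setminus0$, we have $A\cup Z\in\Gamma$ if and only if $0\in\cl_K(A)$.
\end{itemize}
Suppose that $\scl(\Gamma)\le\sigma$. By Lemma \ref{lem:limit} below, $\Gamma$ has a $\sigma$-realization $f$. Then $f(\cdot|Z)$, restricted to the secret and the parties in $E(K)\setminus0$, is a $\sigma$-realization of the port. This is a contradiction, so $\scl(\Gamma)>\sigma$. Since $\log n\le\sigma^{O(1)}$, we get $\scl(\Gamma)\ge(\log n)^c$ for an absolute $c>0$. Every access structure has a finite classical ratio, so $n\to\infty$ as $\sigma\to\infty$. Finally, Lemma \ref{lem:stab} gives $\sst(\Gamma)\ge\scl(\Gamma)$.
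\end{proof}

\subsection{Prerequisite Material}

\begin{lem}\label{lem:limit}
If $\scl(\Gamma)\le\sigma$, then $\Gamma$ has a $\sigma$-realization.
\end{lem}

\begin{proof}
Take $\epsilon$-schemes with $\epsilon\to0$ and ratio at most $\sigma+o(1)$, and divide their entropy functions by $\log q\ge1$. These functions are bounded, so they have a limit point. Fano's inequality gives $H(X_0|X_Q)=o(\log q)$ for $Q\in\Gamma$. The continuity bound for conditional entropy \cite{Winter}, which depends only on $\epsilon$ and $q$, gives $H(X_0|X_U)=(1-o(1))\log q$ for $U\notin\Gamma$. Hence the limit point is a $\sigma$-realization.
\end{proof}

The next lemma is the standard correspondence between a stabilizer code and its classical symplectic code.

\begin{lem}\label{lem:stab}
If $\Gamma$ is self-dual, then $\sst(\Gamma)\ge\scl(\Gamma)$.
\end{lem}

\begin{proof}
Consider a stabilizer $\epsilon$-scheme with $\epsilon<1$. The Weyl operators are labeled by $V=\bigoplus_i(A_i\times\widehat{A_i})$, where the sum includes the discarded system. Let $\Sigma\le V$ be the label group of the stabilizer, and let $\Sigma^\perp$ be its symplectic complement. Then $|\Sigma^\perp/\Sigma|=q^2$.

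Let $Q\in\Gamma$, let $X$ be the set of all systems outside $Q$, and let $V_X$ be the subgroup supported on $X$. We claim that
\begin{equation}\label{eq:clean}
\Sigma^\perp\cap V_X=\Sigma\cap V_X.
\end{equation}
Otherwise some Weyl operator supported on $X$ acts on the code as a non-scalar unitary. Take two eigenvectors $\psi_1,\psi_2$ in the code with different eigenvalues. The orthogonal states $(\psi_1\pm\psi_2)/\sqrt2$ have the same reduced state on $Q$, which is impossible for $\epsilon<1$.

Taking symplectic complements of \eqref{eq:clean} inside $V_X$ shows that $\Sigma^\perp$ and $\Sigma$ have the same projection onto $X$.

Now choose $v\in\Sigma^\perp$ uniformly, let the secret be $v+\Sigma$, and give $v_i$ to party $i$. By \eqref{eq:clean}, $v_Q$ determines the secret. By the statement on projections, $v_X$ is independent of the secret. Since $\Gamma$ is self-dual, every unqualified set lies in such an $X$. This is a classical $0$-scheme, and its ratio $\max_i\log|A_i|^2/\log q^2$ equals that of the stabilizer scheme.
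\end{proof}

\begin{lem}\label{lem:class}
The class $\mathcal{D}$ is closed under direct sums, minors, and adding an element freely on a set. In particular, it is closed under the product $\circ$.
\end{lem}

\begin{proof}
Duality commutes with direct sums and exchanges deletion and contraction, so the first two claims are clear. Let $K$ be obtained from $M\in\mathcal{D}$ by adding $z$ freely on $F$, and write $r^*=r_{M^*}$. The formula for the dual rank gives, for $A\subseteq E(M)$,
\begin{align*}
r_{K^*}(A)&=\min\{r^*(A)+1,\ r^*(A\setminus F)+|A\cap F|\},\\
r_{K^*}(A\cup z)&=r^*(A)+1.
\end{align*}
Now add a coloop $z$ to $M^*$. For each $e\in F$, add an element $e'$ freely on $\{e,z\}$. Delete $F$, and rename each $e'$ as $e$. The result is almost entropic by Proposition \ref{prop:ext}. Compute its rank by \eqref{eq:free}, where $J\subseteq A\cap F$. Among the nonempty $J$, the minimum is attained at $J=A\cap F$. This gives exactly the two formulas above, so the resulting matroid is $K^*$.
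\end{proof}

\begin{lem}\label{lem:product}
Let $s=r(N)$, and let $r$ be the rank function of $M\circ N$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The elements $e^j$ and $b_{e,j}$ have the same closure. Hence $\hat e$, the set $\{e^1,\dots,e^s\}$, and every spanning subset of $N_e$ have the same closure.
\item The copies of $M$ form a direct sum, and $r(\hat A)=s\,r_M(A)$.
\item If $e\notin\cl_M(A)$ and $B\subseteq E(N_e)$, then
\[
r(\hat A\cup B)=s\,r_M(A)+r_{N_e}(B).
\]
\end{enumerate}
Also, $|E(M\circ N)|\le2|E(M)|\,|E(N)|$.
\end{lem}

\begin{proof}
Before the contraction, any two of $e^j,b_{e,j},z_{e,j}$ span the third. This proves (a).

The elements $z_{e,j}$ are independent. Consider a set that meets the $j$-th copy of $M$ in $X^j$ and meets $N_e$ in $B_e$. By \eqref{eq:free}, its rank in $M\circ N$ is the minimum, over $J\subseteq E(M)\times[s]$, of
\[
\sum_jr_M(X^j\cup J^j)+\sum_e\big(r_{N_e}(B_e\cup b_{e,J_e})-|J_e|\big).
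\]
Here $J^j=\{e:(e,j)\in J\}$ and $J_e=\{j:(e,j)\in J\}$. If $B_e=\emptyset$, the term for $e$ vanishes, so we may take $J_e=\emptyset$. Together with (a), this proves (b).

For (c), use (a) to replace $\hat A$ by the $s$ copies of $A$. Only $J_e$ can then be nonempty. Since $e\notin\cl_M(A)$, the expression equals $s\,r_M(A)+r_{N_e}(B\cup b_{e,J_e})$, which is smallest at $J_e=\emptyset$. The size bound holds because $s\le|E(N)|$.
\end{proof}

\section{The Matroid $K$}\label{sec:classical}

In this section we prove the classical lower bound.

\begin{thm}\label{thm:classical}
For every integer $\sigma\ge2$, there is a matroid $K\in\mathcal{D}$ with at most $2^{\sigma^{O(1)}}$ elements, and an element $0$ that is neither a loop nor a coloop, such that the port of $K$ at $0$ has no $\sigma$-realization.
\end{thm}

Proposition \ref{prop:amplify} provides a matroid that is far from being almost entropic. Proposition \ref{prop:gain} turns it into a gadget that forces a gain in mutual information, and Proposition \ref{prop:nest} accumulates these gains.

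\begin{defn}[$\tau(M)$: Cost of $M$]
An almost entropic function $f$ on $E(M)$ is \emph{strict} for $M$ if $f(e|A)\ge1$ whenever $e\notin\cl_M(A)$. For $r(M)\ge1$, let $\tau(M)$ be the minimum of $f(E(M))/r(M)$ over all strict $f$.
\end{defn}

The function $A\mapsto|A|$ is strict, and the minimum is attained by compactness.

\begin{prop}\label{prop:amplify}
There is a matroid $M\in\mathcal{D}$ with $\sigma^{O(1)}$ elements and $\tau(M)>2\sigma+1$.
\end{prop}

\begin{proof}
Let $f$ be strict for $M_0$, with ground set $E$. Adding independent elements one at a time gives
\[
f(A)\ge r_{M_0}(A),\qquad f(E|A)\ge r(M_0)-r_{M_0}(A).
\]
Thus $f(E)\ge r(M_0)$, and equality would force $f=r_{M_0}$. By Proposition \ref{prop:kaced}, $\tau(M_0)>1$.

Next we show that $\tau(M\circ N)\ge\tau(M)\tau(N)$. Let $f$ be strict for $M\circ N$, and let $e\notin\cl_M(A)$. By Lemma \ref{lem:product}(c), $f(\cdot|\hat A)$ is strict for $N_e$. Hence $f(\hat e|\hat A)\ge s\,\tau(N)$, where $s=r(N)$. So $A\mapsto f(\hat A)/(s\,\tau(N))$ is strict for $M$. The value of $f$ on the ground set is therefore at least $s\,\tau(N)\tau(M)r(M)$, and $r(M\circ N)=s\,r(M)$.

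A product of $O(\log\sigma)$ copies of $M_0$ now has the required cost and size, and it lies in $\mathcal{D}$ by Lemma \ref{lem:class}.
\end{proof}

Fix such an $M$. Put $E=E(M)$, $k=|E|$ and $r=r(M)$, and fix a basis $B$ of $M$. The gadget $G$ is obtained from $M$ as follows.
\begin{itemize}[leftmargin=*]
\item Rename each $e\in E$ as $y_e$.
\item For $e\in B$, add $t_e$ parallel to $y_e$.
\item For $e\notin B$, add a coloop $t_e$, and then add $w_e$ freely on $\{t_e,y_e\}$.
\end{itemize}
Put $T=t_E$, $W=w_{E\setminus B}$ and $Y=y_E\cup W$. Then $G\in\mathcal{D}$, and $T$ is a basis of $G$, so $r(G)=k$. For $A,A'\subseteq E$, equation \eqref{eq:free} gives
\begin{equation}\label{eq:G}
r_G(W\cup t_A\cup y_{A'})=k-r+r_M(A\cup A').
\end{equation}
Indeed, the term for $J\subseteq E\setminus B$ is
\[
k-r+r_M(A'\cup(A\cap B)\cup J)+|A\setminus(B\cup J)|,
\]
which is smallest at $J=A\setminus B$. In particular, $Y$ spans $G$.

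\begin{prop}\label{prop:gain}
Let $v\ge1$, and let $F$ be almost entropic on $T\cup Y$ with $F(t)\le\sigma$ for all $t\in T$. Suppose that
\begin{equation}\label{eq:cell}
I_F(t;y|X)\ge v
\end{equation}
whenever $r_G(X)=k-1$ and $t\in T$, $y\in Y$ both lie outside $\cl_G(X)$. Then $I_F(T;Y)>kv+\frac1{2k}$.
\end{prop}

\begin{proof}
Put $\delta=1/(2k)$, and assume that $I_F(T;Y)\le kv+\delta$. In Steps 1 to 3 we construct a strict function for $M$ that costs less than $\tau(M)$.

\step{1} We extend \eqref{eq:cell} to larger sets. Let $T'\subseteq T$, $Y'\subseteq Y$ and $X\subseteq T\cup Y$, and suppose that $X\cup T'$ and $X\cup Y'$ both span $G$. We claim that
\begin{equation}\label{eq:rect}
I_F(T';Y'|X)\ge v\,(k-r_G(X)).
\end{equation}
Choose a basis $a_1,\dots,a_m$ of $G/X$ inside $T'$. As $Y'$ spans $G/X$, we can successively choose $c_1,\dots,c_m\in Y'$ so that each set $\{c_1,\dots,c_i,a_{i+1},\dots,a_m\}$ is a basis of $G/X$. The set
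\[
X_i=X\cup\{c_1,\dots,c_{i-1},a_{i+1},\dots,a_m\}
\]
has rank $k-1$ and spans neither $a_i$ nor $c_i$. The chain rule gives
\begin{align*}
I_F(T';Y'|X)&\ge\sum_iI_F(T';c_i\,|\,X\cup\{c_1,\dots,c_{i-1}\})\\
&\ge\sum_iI_F(a_i;c_i|X_i)\ \ge\ mv,
\end{align*}
which proves \eqref{eq:rect}.

\step{2} We locate the information that each $y_e$ has about $T$. The spanning conditions used below all follow from \eqref{eq:G}.

By \eqref{eq:rect} with $X=t_B$, we have $I_F(T;W)\ge I_F(T;W|t_B)\ge v(k-r)$. Let $F'=F(\cdot|W)$, and write $I$ for $I_{F'}$. Then
\begin{equation}\label{eq:total}
I(T;y_E)\le vr+\delta.
\end{equation}
By \eqref{eq:rect} with $X=W$ and $T'=t_B$, we have $I(t_B;y_E)\ge vr$. Subtracting this from \eqref{eq:total} gives
\begin{equation}\label{eq:basis}
I(T;y_E|t_B)\le\delta.
\end{equation}
Let $\Pi$ be a hyperplane of $M$, and let $e\notin\Pi$. Apply \eqref{eq:rect} with $X=W\cup t_\Pi$, then with $X=W\cup y_e$, and then with $X=W\cup t_\Pi\cup y_\Pi$. This gives
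\begin{align}
I(T;y_e|t_\Pi)&\ge v,\label{eq:outside}\\
I(t_\Pi;y_E)\ge I(t_\Pi;y_E|y_e)&\ge v(r-1),\label{eq:h1}\\
I(T;y_E|t_\Pi\cup y_\Pi)&\ge v.\label{eq:h2}
\end{align}
By the chain rule, $I(T;y_E)$ is the sum of $I(t_\Pi;y_E)$, $I(T;y_\Pi|t_\Pi)$ and $I(T;y_E|t_\Pi\cup y_\Pi)$. So \eqref{eq:total}, \eqref{eq:h1} and \eqref{eq:h2} imply
\begin{equation}\label{eq:inside}
I(T;y_\Pi|t_\Pi)\le\delta.
\end{equation}

\step{3} We copy each $y_e$ independently over $T$. Suppose first that $F'$ is a multiple of an entropy function, and measure all entropies in that scale. Let $(Z_e)_{e\in E}$ be conditionally independent given $T$, with $(T,Z_e)$ distributed as $(T,y_e)$. Define
\[
f(A)=I(T;Z_A)=H(Z_A)-\sum_{e\in A}H(Z_e|T).
\]
Conditional independence gives $H(Z_e|T)\le H(Z_e|Z_{E\setminus e})$. So $f$ is almost entropic, by tightening. It also gives, for $C\subseteq T$,
\begin{equation}\label{eq:subadd}
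I(T;Z_A|C)\le\sum_{e\in A}I(T;y_e|C).
\end{equation}
Let $e\notin\cl_M(A)$, and choose a hyperplane $\Pi\supseteq A$ with $e\notin\Pi$. Then
\begin{align}
f(e|A)&=H(Z_e|Z_A)-H(Z_e|T)\nonumber\\
&\ge H(Z_e|Z_A,t_\Pi)-H(Z_e|T)\nonumber\\
&=I(T;y_e|t_\Pi)-I(Z_A;Z_e|t_\Pi)\nonumber\\
&\ge I(T;y_e|t_\Pi)-I(Z_A;T|t_\Pi)\label{eq:markov}\\
&\ge v-k\delta\ \ge\ \tfrac12,\label{eq:strict}
\end{align}
where \eqref{eq:markov} holds because $Z_A$ and $Z_e$ are independent given $T$, and \eqref{eq:strict} follows from \eqref{eq:outside}, \eqref{eq:inside} and \eqref{eq:subadd}. By \eqref{eq:basis} and \eqref{eq:subadd},
\begin{equation}\label{eq:budget}
f(E)\le H(t_B)+I(T;Z_E|t_B)\le\sigma r+\tfrac12.
\end{equation}

For a general $F'$, apply this construction to multiples of entropy functions converging to $F'$. Then \eqref{eq:strict} and \eqref{eq:budget} hold up to $o(1)$. The functions $f$ are bounded, and any limit point is almost entropic and satisfies both inequalities exactly.

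Thus $2f$ is strict for $M$, and $\tau(M)\le(2\sigma r+1)/r\le2\sigma+1$. This contradicts the choice of $M$.
\end{proof}

We now define matroids $G_d\in\mathcal{D}$, each with a basis $T_d$ and a spanning set $Y_d$ disjoint from it. Let $G_0$ consist of two parallel non-loop elements, one forming $T_0$ and the other forming $Y_0$. Given $G_d$, let $s=|T_d|$, and let
\[
G_{d+1}=G\circ G_d,
\]
where $T_d=\{b_1,\dots,b_s\}$ is the fixed basis. For $t\in T$, put $\tilde t=\{t^1,\dots,t^s\}$. For $y\in Y$, let $\tilde y$ be the copy of $Y_d$ in the block $\hat y$. Put $\tilde X=\bigcup_{x\in X}\tilde x$, and let $T_{d+1}=\tilde T$ and $Y_{d+1}=\tilde Y$. By Lemma \ref{lem:product}, $\tilde X$ and $\hat X$ have the same closure. So $T_{d+1}$ is a basis and $Y_{d+1}$ is spanning.

\begin{defn}[Admissible Function]
An almost entropic function $f$ on $T_d\cup Y_d\cup0$ is admissible for $G_d$ if $f(t)\le\sigma$ for all $t\in T_d$ and, for $X\subseteq T_d\cup Y_d$, the value $f(0|X)$ is $0$ when $X$ spans $G_d$ and $1$ otherwise.
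\end{defn}

\begin{prop}\label{prop:nest}
If $f$ is admissible for $G_d$, then
\[
I_f(T_d;Y_d)\ge\Big(1+\frac d{2k^2}\Big)|T_d|.
\]
\end{prop}

\begin{proof}
For $d=0$, each of the two elements $t,y$ determines $0$. Hence $I_f(t;y)=I_f(t\cup0;y\cup0)\ge f(0)=1$.

Assume the claim for $d$, and put $v=1+d/(2k^2)$. Let $f$ be admissible for $G_{d+1}$, and define $F(X)=f(\tilde X)/s$ for $X\subseteq T\cup Y$. Then $F$ is almost entropic and $F(t)\le\sigma$ for $t\in T$.

To check \eqref{eq:cell}, let $r_G(X)=k-1$, and let $t\in T$ and $y\in Y$ lie outside $\cl_G(X)$. Then $t$ and $y$ are parallel in $G/X$. By Lemma \ref{lem:product}(a) and (b), the elements $t^j$, $y^j$ and $b_{y,j}$ are therefore parallel in $G_{d+1}/\tilde X$. Let $J\subseteq[s]$ and $C\subseteq Y_d$, and let $C_y$ be the copy of $C$ in $\tilde y$. Lemma \ref{lem:product}(c) shows that
\[
\tilde X\cup\{t^j:j\in J\}\cup C_y
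\]
has rank $s(k-1)+r_{G_d}(b_J\cup C)$. So this set spans $G_{d+1}$ if and only if $b_J\cup C$ spans $G_d$.

It follows that $f(\cdot|\tilde X)$, restricted to $\tilde t\cup\tilde y\cup0$ and with $t^j$ renamed $b_j$, is admissible for $G_d$. By the induction hypothesis, $I_f(\tilde t;\tilde y|\tilde X)\ge vs$, which is \eqref{eq:cell}. Proposition \ref{prop:gain} now gives
\[
I_f(T_{d+1};Y_{d+1})=s\,I_F(T;Y)>\Big(v+\frac1{2k^2}\Big)ks,
\]
and $ks=|T_{d+1}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
Take $d=2k^2\sigma$. An admissible function for $G_d$ would satisfy $I_f(T_d;Y_d)\le f(T_d)\le\sigma|T_d|$, contrary to Proposition \ref{prop:nest}. So there is none.

Let $K$ be obtained by adding $0$ freely on the whole ground set of $G_d$. Then $K\in\mathcal{D}$, the element $0$ is neither a loop nor a coloop, and the port at $0$ consists of the spanning sets of $G_d$. A $\sigma$-realization of the port would restrict to an admissible function. Finally, $|E(G)|\le3k$, so
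\[
|E(K)|\le2(6k)^d+1\le2^{\sigma^{O(1)}}.\qedhere
\]
\end{proof}

\section{The Access Structure $\Gamma$}\label{sec:quantum}

In this section we construct the access structure and its quantum scheme.

\begin{thm}\label{thm:quantum}
Let $K\in\mathcal{D}$, and let $0$ be neither a loop nor a coloop of $K$. There is a self-dual access structure $\Gamma$ on at most $4|E(K)|$ parties with $\sq(\Gamma)=1$ and with the following property. The parties include the elements of $E(K)\setminus0$ and a set $Z$ disjoint from them, and for $A\subseteq E(K)\setminus0$,
\[
A\cup Z\in\Gamma\iff0\in\cl_K(A).
\]
\end{thm}

We use three standard facts from quantum coding theory.

\begin{prop}\label{prop:coding}
The following statements hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item \emph{(Decoupling \cite{HHWY}.)} Let $\psi_{oU}$ be a state in which the system $o$ has dimension $D$, and let $\Theta$ be a Haar random projection of rank $q$ on $o$. Then
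\begin{multline*}
\mathbb{E}\Big\|\frac Dq\,\Theta\psi_{oU}\Theta-\frac\Theta q\otimes\psi_U\Big\|_1\\
\le\big(q\cdot\rank\psi_U\cdot\tr\psi_{oU}^2\big)^{1/2}.
\end{multline*}
\item \emph{(Expurgation \cite{BKN}.)} If a channel on $\mathbb{C}^q$ has entanglement fidelity $1-o(1)$ for the maximally mixed input, then there is a subspace of dimension at least $q/2$ on which all pure states are sent with fidelity $1-o(1)$. On any subspace with this property, the channel is within $o(1)$ of the identity in the diamond norm.
\item \emph{(Information and disturbance \cite{KSW}.)} If a channel can be inverted up to diamond distance $o(1)$, then its complementary channel is within diamond distance $o(1)$ of a constant channel.
\end{enumerate}
The error terms in (b) and (c) do not depend on the dimensions.
\end{prop}

In (a), the dimension of $U$ has been replaced by $\rank\psi_U$, which is allowed because $U$ can be restricted to the support of $\psi_U$.

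\begin{proof}[Proof of Theorem \ref{thm:quantum}]
In this proof $E=E(K)$, $\ell$ is the rank function of $K^*$, and $\rho=\ell(E)$. The function $\ell$ is almost entropic, and $\rho\ge1$ because $0$ is not a coloop. Steps 1 and 2 define $\Gamma$ and relate it to $K$. Steps 3 to 5 construct the scheme.

\step{1} We define $\Gamma$. Take one \emph{register} for each $e\in E$, with two positions $e'$ and $e''$. Take one more register $R$, with $2\rho$ positions. Let $\Omega$ be the set of all positions, so $|\Omega|\le4|E|$. For a set $J$ of registers, let $\Omega_J$ be the set of their positions. For $J\subseteq E$, put
\[
h(J)=2\ell(J),\qquad h(J\cup R)=2\ell(E\setminus J).
\]
The function $h$ is invariant under complementation. It is submodular: for two sets that both contain $R$ or both avoid $R$ this is the submodularity of $\ell$, and in the remaining case it follows from the monotonicity of $\ell$. For $A\subseteq\Omega$, define
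\begin{equation}\label{eq:S}
S(A)=\min_{J\subseteq E\cup R}\big\{h(J)+|A\triangle\Omega_J|\big\}.
\end{equation}
The expression in braces is submodular in the pair $(A,J)$, so $S$ is submodular. Also $S\ge0$, $S(\emptyset)=0$ and $S(A)=S(\Omega\setminus A)$. As $h(J)$ and $|\Omega_J|$ are even, $S(A)\equiv|A|\pmod2$. Adding one position to $A$ changes $S(A)$ by at most $1$, and hence by exactly $\pm1$.

Let $o=0'$ and $P=\Omega\setminus o$, and put
\[
\Gamma=\{A\subseteq P:\ S(o|A)=-1\}.
\]
Submodularity shows that $\Gamma$ is upward closed, and $S\ge0$ shows that $\emptyset\notin\Gamma$. The symmetry of $S$ gives $S(o|P\setminus A)=-S(o|A)$, so $\Gamma$ is self-dual.

\step{2} We find the port of $K$ inside $\Gamma$. Let $Z=\Omega_R$, and for $A\subseteq E$ let $A'=\{e':e\in A\}$. We claim that
\begin{equation}\label{eq:dual}
S(A'\cup Z)=|A|+2\ell(E\setminus A).
\end{equation}
For $J\subseteq E$, the term of \eqref{eq:S} for $J\cup R$ is
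\[
|A|+2\ell(E\setminus J)+2|J\setminus A|.
\]
It is at least the right side of \eqref{eq:dual}, with equality for $J=A$. The terms without $R$ are at least $|A|+2\rho$, so they are no smaller. This proves \eqref{eq:dual}.

Since $r_K(A)=|A|+\ell(E\setminus A)-\rho$, we obtain, for $A\subseteq E\setminus0$,
\[
S(o|A'\cup Z)=2\,r_K(0|A)-1.
\]
So $A'\cup Z\in\Gamma$ if and only if $0\in\cl_K(A)$. We identify each $e\ne0$ with the party $e'$.

\step{3} We build a pure state whose ranks and purities are described by $S$. Apply Proposition \ref{prop:cy} to $\ell$, and choose integers $D=2^{(1/2+o(1))\Lambda}$ with $|C_e|\le D^2$ for all $e$ and $|C|\le D^{2\rho}$. All asymptotics below are for fixed $K$ and $D\to\infty$. Place a system of dimension $D$ at every position. Each register is then large enough to hold its part of
\[
|\phi\rangle=|C|^{-1/2}\sum_{x\in C}\Big(\bigotimes_{e\in E}|x_e\rangle_e\Big)\otimes|x\rangle_R.
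\]
For $J\subseteq E$, the state $\phi_J$ is the uniform mixture over $C_J$. The state $\phi_{J\cup R}$ has the same nonzero spectrum as $\phi_{E\setminus J}$. Hence, for every set $J$ of registers,
\begin{equation}\label{eq:flat}
\rank\phi_J=(\tr\phi_J^2)^{-1}=D^{h(J)+o(1)}.
\end{equation}
Apply an independent Haar random unitary to each register, and call the resulting state $\psi$. Moving one position across a cut changes the Schmidt rank by a factor of at most $D$. So \eqref{eq:S} and \eqref{eq:flat} give
\begin{equation}\label{eq:rank}
\rank\psi_A\le D^{S(A)+o(1)},\qquad A\subseteq\Omega.
\end{equation}

For the purity, write $\tr\psi_A^2=\tr[(\psi\otimes\psi)\mathsf{F}_A]$, where $\mathsf{F}_A$ swaps the two copies of $A$. Consider one register, whose parts inside and outside $A$ have dimensions $a$ and $b$. Averaging over its unitary replaces the swap of the first part by $\alpha\mathsf{I}+\beta\mathsf{F}$, where $\mathsf{F}$ swaps the whole register. Comparing traces against $\mathsf{I}$ and $\mathsf{F}$ gives
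\[
\alpha=\frac{a(b^2-1)}{a^2b^2-1}\le\frac1a,\qquad
\beta=\frac{b(a^2-1)}{a^2b^2-1}\le\frac1b.
\]
Expanding the product over the registers, we get
\[
\mathbb{E}\tr\psi_A^2\le\sum_JD^{-|A\triangle\Omega_J|}\tr\phi_J^2\le D^{-S(A)+o(1)}.
\]
The number of sets $A$ is fixed. By Markov's inequality and a union bound, we can fix the unitaries so that
\begin{equation}\label{eq:purity}
\tr\psi_A^2\le D^{-S(A)+o(1)},\qquad A\subseteq\Omega.
\end{equation}

\step{4} We extract an encoder. If $U\subseteq P$ and $U\notin\Gamma$, then $S(U\cup o)=S(U)+1$. By \eqref{eq:rank} and \eqref{eq:purity}, there is a nonnegative $\theta=o(1)$ such that
\[
\rank\psi_U\cdot\tr\psi_{oU}^2\le D^{-1+\theta}
\]
for all such $U$. Put $q=\lfloor D^{1-\theta-1/\sqrt{\log D}}\rfloor$. Then the bound in Proposition \ref{prop:coding}(a) tends to $0$. Summing it over $U$, we find one projection $\Theta$ for which the normalized vector $|\chi\rangle\propto\Theta|\psi\rangle$ satisfies
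\begin{equation}\label{eq:dec}
\big\|\chi_{oU}-(\Theta/q)\otimes\psi_U\big\|_1=o(1),\qquad U\notin\Gamma.
\end{equation}
The normalization is harmless, since the case $U=\emptyset$ shows that $(D/q)\|\Theta|\psi\rangle\|^2\to1$.

By \eqref{eq:dec} for $U=\emptyset$ and Uhlmann's theorem, $\chi$ is within $o(1)$ of a state obtained by applying an isometry $\mathsf{V}:\mathbb{C}^q\to\bigotimes_{i\in P}\mathbb{C}^D$ to one half of a maximally entangled state. Let $Q\in\Gamma$. Then $P\setminus Q\notin\Gamma$, so by \eqref{eq:dec} the reference system $o$ is nearly uncorrelated with $P\setminus Q$. Uhlmann's theorem gives a decoder on $Q$ such that encoding by $\mathsf{V}$ followed by decoding is a channel $\mathcal{N}_Q$ with entanglement fidelity $1-o(1)$.

\step{5} We pass to the worst case and compute the ratio. Apply Proposition \ref{prop:coding}(b) to the average of the channels $\mathcal{N}_Q$. Their number is fixed, so on the resulting subspace each $\mathcal{N}_Q$ sends every pure state with fidelity $1-o(1)$. Restrict $\mathsf{V}$ to this subspace. Every qualified set then decodes with diamond error $o(1)$. If $U\notin\Gamma$, the channel to $U$ is complementary to the channel to $P\setminus U\in\Gamma$. By Proposition \ref{prop:coding}(c), it is within $o(1)$ of a constant channel. The ratio is at most $\log D/\log(q/2)$, which tends to $1$. Hence $\sq(\Gamma)\le1$.

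For the reverse inequality, take $U\notin\Gamma$ and $i$ with $U\cup i\in\Gamma$. In any quantum $\epsilon$-scheme with secret dimension $q$, encode one half of a maximally entangled state. As $\epsilon\to0$, the mutual information with the other half is $o(\log q)$ for $U$ and $(2-o(1))\log q$ for $U\cup i$, by \cite{Winter}. The difference is at most $2\log\dim\mathcal{H}_i$. So $\sq(\Gamma)\ge1$.
\end{proof}

\begin{rem}
By Step 1, $(S(A)+|A|)/2$ is the rank function of a matroid whose port at $o$ is $\Gamma$. Shannon inequalities therefore give no lower bound above $1$ for $\scl(\Gamma)$. Our lower bound goes beyond them through Proposition \ref{prop:kaced} and the copies in Step 3 of Proposition \ref{prop:gain}, an operation that no-cloning forbids for general quantum shares.
\end{rem}

\begin{rem}
View the parties as storage nodes of equal size and the members of $\Gamma$ as decoding sets. Theorem \ref{thm:main} then says that general codes store asymptotically one node's worth of quantum data, while stabilizer codes, and CSS codes in particular, store at most a $(\log n)^{-c}$ fraction of this amount. The capacity in \cite{SunJafar} is defined with exact recovery, whereas our codes have vanishing error.
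\end{rem}

\section{Concluding Remarks}

We compared the optimal information ratios of quantum and classical secret sharing. For the self-dual access structures built here, a quantum secret can be shared at ratio $1$, while classical schemes and stabilizer schemes need ratio at least $(\log n)^c$. Thus no conversion of quantum schemes into classical ones, or into stabilizer ones, preserves the ratio up to a constant factor. The lower bounds hold both with vanishing error and with zero error. The quantum schemes use random unitaries and have vanishing error, and we have not shown that this error can be made zero. We also do not know how fast the classical ratio can grow with $n$ when the quantum ratio is $1$.

\end{document}
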